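\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theoremAlph}{Theorem}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{An obstruction to positive Ricci curvature on simply-connected connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

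\begin{abstract}
We ask whether positive Ricci curvature survives connected sums of simply-connected spaces, and show that for orbifolds it does not. The connected sum of two weighted projective planes with isolated singularities is simply-connected and admits positive scalar curvature. We prove that it admits positive Ricci curvature if and only if one of the six weights equals $1$. We also find simply-connected orbifolds of positive sectional curvature that have no core metric. The obstruction is the index of an elliptic operator on $1$-forms twisted by a self-dual line bundle. As an application, we prove the Montgomery--Yang conjecture for circle actions on $S^5$ whose orbit space admits non-negative Ricci curvature. The connected sum problem for smooth manifolds remains open.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Our starting point is the following problem, see \cite[Question 1.1]{Re24}.

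\begin{question}\label{Q:sum}
Suppose that $M_1$ and $M_2$ are closed, have the same dimension and admit metrics of positive Ricci curvature, and that one of them is simply-connected. Must $M_1\#M_2$ admit a metric of positive Ricci curvature?
\end{question}

The assumption on the fundamental group is forced by the theorem of Bonnet--Myers. For positive scalar curvature the answer is affirmative \cite{GL80}, and the results on Question \ref{Q:sum} point the same way. Positive Ricci curvature was constructed on sums of two rank one symmetric spaces by Cheeger \cite{Ch73}, on sums of products of spheres by Sha--Yang \cite{SY91}, and on sums of copies of $\pm\C P^2$ by Perelman \cite{Pe97}. Burdick \cite{Bu19} isolated the property of the summands on which Perelman's argument depends.

\begin{definition}\label{D:core}
A closed $n$-dimensional manifold $M$ \emph{admits a core metric} if the complement of an open $n$-disc in $M$ has a metric of positive Ricci curvature whose boundary is round and has positive principal curvatures.
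\end{definition}

Any connected sum of manifolds with core metrics admits positive Ricci curvature \cite{Pe97,Bu19}. Core metrics have been found on projective spaces \cite{Bu19}, on many sphere bundles \cite{Bu20}, and by Reiser \cite{Re24} on a large class of fibre bundles. As pointed out in \cite{Re24}, no simply-connected manifold of positive Ricci curvature is known to lack one. More generally, the classical obstructions to positive Ricci curvature on a closed manifold all come from the fundamental group or from scalar curvature.

Question \ref{Q:sum} and Definition \ref{D:core} make equal sense for orbifolds with isolated singularities, with discs and connected sums taken in the smooth locus. Here simply-connected means that the smooth locus is simply-connected. The theorem of Bonnet--Myers continues to hold, and so do the theorems of Gromov--Lawson and Perelman--Burdick, whose proofs only change the metric near the necks. We show that in this setting the answer to Question \ref{Q:sum} is negative, even if both summands are simply-connected and positively curved.

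For pairwise coprime positive integers $w=(w_0,w_1,w_2)$, the \emph{weighted projective plane} $\C P(w)$ is the quotient of $S^5\subseteq\C^3$ by the circle action with weights $w$. We give it the complex orientation. It is a simply-connected orbifold with isolated singularities and positive sectional curvature.

\begin{theoremAlph}\label{T:sum}
The orbifold $\C P(w)\#\C P(w')$ is simply-connected and admits a metric of positive scalar curvature. It admits a metric of positive Ricci curvature if and only if one of the six weights equals $1$. If none does, it does not even admit a metric of non-negative Ricci curvature.
\end{theoremAlph}

The smallest counterexample of this form is $\C P(2,3,5)\#\C P(2,3,5)$. The number of singular points is not the cause, since every connected sum of copies of $\C P(1,2,3)$ admits positive Ricci curvature, see Theorem \ref{T:many}. To our knowledge, Theorem \ref{T:sum} gives the first closed simply-connected orbifolds for which positive scalar curvature is possible and positive Ricci curvature is not. It also leads to the first examples without core metrics.

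\begin{theoremAlph}\label{T:core}
The orbifold $\C P(w)$ admits a core metric if and only if one of its weights equals $1$.
\end{theoremAlph}

Both theorems rest on a general obstruction. Let $X$ be a closed, oriented $4$-orbifold with isolated singularities and let $L$ be a Hermitian orbifold line bundle over $X$. A metric and a unitary connection $A$ define an elliptic operator
\[ D_A=d_A^*\oplus\sqrt2\,d_A^+\colon\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L). \]
Its complex index $I(X,L)$ depends neither on the metric nor on $A$.

\begin{theoremAlph}\label{T:obstruction}
Suppose that $b^-(X)=0$. Then the following holds for every $L$.
\begin{enumerate}
\item If $X$ admits positive Ricci curvature, or if $X$ is simply-connected and admits non-negative Ricci curvature, then $I(X,L)\leq0$.
\item If $X$ admits a core metric, then $I(X,L)\leq-1$.
\item If $X$ admits a metric with $\Ric\cdot\diam^2\geq-\Lambda$, then $I(X,L)\leq C(\Lambda)$ for a constant depending only on $\Lambda$.
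\end{enumerate}
\end{theoremAlph}

The examples of Sha--Yang and Perelman show that Gromov's bound on Betti numbers \cite{Gr81} has no analogue for Ricci curvature. For the summands above, however, a bound of this type does hold.

\begin{corollaryAlph}\label{C:diam}
Let $X$ be a connected sum of $\ell$ weighted projective planes, none of which has a weight equal to $1$. If $X$ admits a metric with $\Ric\cdot\diam^2\geq-\Lambda$, then $\ell\leq C(\Lambda)+1$.
\end{corollaryAlph}

Our last result concerns smooth manifolds. A smooth circle action is \emph{pseudofree} if it has no fixed points and only finitely many non-free orbits. The Montgomery--Yang conjecture predicts that a pseudofree action on $S^5$ has at most three non-free orbits, see \cite{MY72,FS87,Ko08}. It was proved for actions extending to $O(2)$ by Fintushel--Stern \cite{FS87}, and its algebraic analogue was proved for log del Pezzo surfaces by Hwang--Keum \cite{HK14}.

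\begin{theoremAlph}\label{T:circle}\leavevmode
\begin{enumerate}
\item A pseudofree circle action on $S^5$ has at most three non-free orbits if its orbit space admits an orbifold metric of non-negative Ricci curvature. This is the case if the action is generated by a unit Killing field of a metric of non-negative Ricci curvature on $S^5$.
\item There is a pseudofree circle action on a closed, simply-connected $5$-manifold whose generator is a unit Killing field for some metric of positive scalar curvature, but for no metric of non-negative Ricci curvature. It is an equivariant connected sum of two linear actions on $S^5$.
\end{enumerate}
\end{theoremAlph}

We stress that we do not settle Question \ref{Q:sum} for manifolds, where the index in Theorem \ref{T:obstruction} gives no information (Remark \ref{R:smooth}). What Theorem \ref{T:sum} shows is that an affirmative answer cannot come from any argument that also applies in the presence of isolated quotient singularities.

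To explain the idea, recall Bochner's version of the fundamental group obstruction. Non-trivial flat bundles on both summands produce a twisted harmonic $1$-form on the connected sum, and positive Ricci curvature excludes such a form. In dimension four flatness can be weakened to self-duality, because the Weitzenb\"ock formula for $D_A$ involves only the Ricci tensor and the anti-self-dual curvature of $A$. If $b^-=0$, then every line bundle has a self-dual connection, whatever the metric. It remains to see that $\OO(1)\to\C P(w)$ behaves like a non-trivial flat bundle when it has no holomorphic sections, which happens exactly when no weight equals $1$.

The Weitzenb\"ock formula is classical in gauge theory \cite{BL81,FU84}, and it has been used together with positive Ricci curvature to prove vanishing results for the Kapustin--Witten equations \cite{GU12}. The index of the operator of opposite chirality on orbifolds was studied by Fintushel--Stern \cite{FS85}. The new point here is that $I(X,L)$ can be positive on simply-connected orbifolds of positive scalar curvature.

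Section \ref{S:prel} collects facts on orbifolds and on gluing. In Section \ref{S:obs} we prove Theorem \ref{T:obstruction} and compute the index. Section \ref{S:blocks} contains the constructions needed for the existence statements. The remaining results are deduced in Section \ref{S:app}.

\section{Preliminaries}\label{S:prel}

Principal curvatures of a boundary are taken with respect to the outward normal, and a boundary is \emph{convex} if they are all positive. We write $ds_n^2$ for the round metric of radius $1$.

\subsection{Orbifolds}\label{SS:orb}

All orbifolds are connected, oriented and $4$-dimensional, with isolated singularities and smooth (possibly empty) boundary. Thus a singular point $x$ has a neighbourhood $\R^4/\Gamma_x$, where $\Gamma_x\subseteq SO(4)$ acts freely on $S^3$. We denote the smooth locus by $X_\reg$ and the oppositely oriented orbifold by $-X$. Metrics, bundles and forms are understood in the orbifold sense.

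Hodge theory holds on closed orbifolds \cite{Ba56}. In particular, $b^-(X)=0$ if and only if all harmonic $2$-forms are self-dual. By Kawasaki's index theorem \cite{Ka81}, $I(X,L)$ is the integral of a universal polynomial in the curvatures, plus one term for each singular point $x$. This term depends only on the actions of $\Gamma_x$ on $T_xX$ and $L_x$.

The smooth locus of $\C P(w)$ is the quotient of the complement of at most three circles in $S^5$, so it is simply-connected. We have $b^+=1$ and $b^-=0$, and the quotient metric has positive sectional curvature by O'Neill's formula. Moreover, $\C P(w)$ is a K\"ahler orbifold with holomorphic line bundles $\OO(k)$. Let $S_k$ be the space of polynomials in three variables of weighted degree $k$. By \cite[Section 1.4]{Do82},
\begin{equation}\label{EQ:cohom}
H^0(\OO(k))=S_k,\qquad H^1(\OO(k))=0,\qquad H^2(\OO(k))\cong (S_{-k-w_0-w_1-w_2})^*.
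\end{equation}

\subsection{Gluing and deforming}

The following result only changes the metrics near the boundary, so it applies to orbifolds.

\begin{proposition}[{\cite{Pe97}, see also \cite{BWW19}}]\label{P:glue}
Suppose that two compact spaces of positive Ricci curvature are glued along an isometry of boundary components, and that the sum of the second fundamental forms is positive definite. Then the glued space has a metric of positive Ricci curvature that agrees with the given ones outside an arbitrarily small neighbourhood of the gluing area.
\end{proposition}

\begin{proposition}[{\cite[Theorem 7]{Bu20}}]\label{P:isotopy}
Let $h_0$ and $h_1$ be joined by a path of Ricci-positive metrics on a closed manifold $N$, and let $\nu\in(0,1)$. Then $[0,1]\times N$ has a metric of positive Ricci curvature that induces $h_0$ on $\{0\}\times N$, with principal curvatures at least $-\nu$, and a multiple of $h_1$ on $\{1\}\times N$, which is convex.
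\end{proposition}

\begin{lemma}\label{L:round}
Let $Z$ be a compact orbifold of positive Ricci curvature with totally geodesic boundary. If the boundary metric is joined to $h$ by a path of Ricci-positive metrics, then $Z$ has a metric of positive Ricci curvature with convex boundary that induces $h$.
\end{lemma}
\begin{proof}
Let $f$ be a function that vanishes on $\partial Z$ and has positive outward derivative there. For small $\varepsilon>0$, multiplying the metric by $e^{2\varepsilon f}$ keeps the Ricci curvature positive and makes the boundary convex. Now attach the cylinder of Proposition \ref{P:isotopy} by Proposition \ref{P:glue}, and rescale.
\end{proof}

\section{The obstruction}\label{S:obs}

In this section $X$ is closed.

\subsection{A vanishing theorem}

We include the proof of the Weitzenb\"ock formula, since the argument depends on the exact cancellation in it.

\begin{lemma}\label{L:Weitz}
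If the curvature $F$ of $A$ is self-dual, then $D_A^*D_A=\nabla^*\nabla+\Ric$ on $\Omega^1(L)$.
\end{lemma}
\begin{proof}
Let $a\in\Omega^1(L)$. We work in an orthonormal frame, sum over repeated indices, and write $(\alpha,\beta)=\sum_{i<j}\alpha_{ij}\beta_{ij}$ for complex $2$-forms. We have
\[ |d_Aa|^2=|\nabla a|^2-\nabla_ia_j\overline{\nabla_ja_i}\qquad\text{and}\qquad \nabla_j\nabla_ia_j=\nabla_i\nabla_ja_j+\Ric_{ij}a_j+F_{ji}a_j. \]
Integration by parts therefore gives
\begin{equation}\label{EQ:Bochner}
\|d_Aa\|^2+\|d_A^*a\|^2=\|\nabla a\|^2+\int_X\Ric(a,\bar a)+\int_X(F,a\wedge\bar a).
\end{equation}
Next, $d(d_Aa\wedge\bar a)=F\wedge a\wedge\bar a+d_Aa\wedge\overline{d_Aa}$. Since $F$ is self-dual, $F\wedge a\wedge\bar a=(F,a\wedge\bar a)\,\mathrm{vol}$, and Stokes' theorem yields
\begin{equation}\label{EQ:Stokes}
\|d_A^+a\|^2-\|d_A^-a\|^2=-\int_X(F,a\wedge\bar a).
\end{equation}
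Adding \eqref{EQ:Bochner} and \eqref{EQ:Stokes}, we obtain
\[ \|D_Aa\|^2=\|d_A^*a\|^2+2\|d_A^+a\|^2=\|\nabla a\|^2+\int_X\Ric(a,\bar a). \]
The claim follows by polarization.
\end{proof}

\subsection{Computing the index}

Given line bundles $L_i\to X_i$, we obtain a line bundle $L_1\#L_2$ over $X_1\#X_2$ by gluing along trivializations over the removed discs.

\begin{lemma}\label{L:sum}
We have $I(X_1\#X_2,L_1\#L_2)=I(X_1,L_1)+I(X_2,L_2)+1$.
\end{lemma}
\begin{proof}
Choose metrics that are round cylinders of the same radius near the boundaries of the two discs, and connections that are trivial near the discs. Cutting along these boundaries and regluing turns $X_1\sqcup X_2$ into $(X_1\#X_2)\sqcup S^4$. This changes neither the curvature integral nor the singular terms in Kawasaki's formula. Hence
\[ I(X_1,L_1)+I(X_2,L_2)=I(X_1\#X_2,L_1\#L_2)+I(S^4,\C). \]
For the trivial bundle the index is $b_1-b_0-b^+$, so $I(S^4,\C)=-1$.
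\end{proof}

\begin{lemma}\label{L:wpp}
We have $I(\C P(w),\OO(1))=-\#\{i\mid w_i=1\}$ and $I(\C P(w),\C)=-2$.
\end{lemma}
\begin{proof}
Use a K\"ahler metric with K\"ahler form $\omega$ and the Chern connection on $L=\OO(k)$. Then $\Lambda^+\otimes\C=\C\omega\oplus\Lambda^{2,0}\oplus\Lambda^{0,2}$. Write $a=a'+a''$ according to type. The $(2,0)$- and $(0,2)$-parts of $d_A^+a$ are $\partial_Aa'$ and $\bar\partial_Aa''$. We have $d_A^*a=\partial_A^*a'+\bar\partial_A^*a''$, and by the K\"ahler identities the $\omega$-part of $d^+_Aa$ is a non-zero constant multiple of $\partial_A^*a'-\bar\partial_A^*a''$. Up to an isomorphism of the target, $D_A$ is therefore the direct sum of
\[ \bar\partial_A^*\oplus\bar\partial_A\colon\Omega^{0,1}(L)\to\Omega^{0,0}(L)\oplus\Omega^{0,2}(L)\quad\text{and}\quad\partial_A^*\oplus\partial_A\colon\Omega^{1,0}(L)\to\Omega^{0,0}(L)\oplus\Omega^{2,0}(L). \]
The first operator has index $-\chi(L)$, where $\chi$ denotes the holomorphic Euler characteristic. The second is conjugate to the first operator for $L^{-1}$. Thus
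\[ I(\C P(w),\OO(k))=-\chi(\OO(k))-\chi(\OO(-k)). \]
By \eqref{EQ:cohom} we have $\chi(\OO)=1$, $\chi(\OO(-1))=0$ and $\chi(\OO(1))=\dim S_1=\#\{i\mid w_i=1\}$.
\end{proof}

\begin{lemma}\label{L:Euler}
Suppose that $X$ has $m$ singular points and that each $\Gamma_x$ acts non-trivially on $L_x$. Then
\[ I(X,L)+I(-X,L)=m-e(X), \]
where $e(X)$ is the Euler characteristic of the underlying space.
\end{lemma}
\begin{proof}
The sum of the two operators maps $\Omega^1(L)^{\oplus 2}$ to $\Omega^0(L)^{\oplus 2}\oplus\Omega^2(L)$. Its symbol is isomorphic to that of $d_A+d_A^*\colon\Omega^{\mathrm{odd}}(L)\to\Omega^{\mathrm{even}}(L)$. By Kawasaki's formula for the twisted de Rham operator, the negative of its index is
\[ \Big(e(X)-\sum_x\big(1-\tfrac1{|\Gamma_x|}\big)\Big)+\sum_x\frac1{|\Gamma_x|}\sum_{\gamma\in\Gamma_x\setminus\{1\}}\mathrm{tr}(\gamma|L_x). \]
Here the first term is the Gauss--Bonnet integral. Each inner sum equals $-1$, so the total is $e(X)-m$.
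\end{proof}

\subsection{Proof of Theorem \ref{T:obstruction}}

\begin{proof}[Proof of Theorem \ref{T:obstruction}]
Fix a metric on $X$. By adding an imaginary $1$-form to any unitary connection on $L$, we obtain a connection $A$ with harmonic curvature. Since $b^-(X)=0$, this curvature is self-dual and Lemma \ref{L:Weitz} applies. In each case we use that $I(X,L)\leq\dim\ker D_A$.

(1) If $\Ric>0$, then $\ker D_A=0$. Now let $\Ric\geq0$ and let $X$ be simply-connected. Suppose that $0\neq a\in\ker D_A$. Then $a$ is parallel, so $\beta=i\,a\wedge\bar a$ is a parallel real $2$-form. It is harmonic and hence self-dual. Since $\beta\wedge\beta=0$, it follows that $\beta=0$. Thus at each point $a$ is the product of a real covector with an element of $L$, and these covectors span a parallel line subbundle of $T^*X_\reg$. As $X_\reg$ is simply-connected, this line bundle has a non-zero parallel section. The section extends across the singular points in the orbifold charts, which contradicts $b_1(X)=0$.

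(2) Glue two copies of $X\setminus (D^4)^\circ$ along an orientation-reversing isometry of their round boundaries. By Proposition \ref{P:glue}, $X\#X$ admits positive Ricci curvature. Since $b^-(X\#X)=0$, part (1) and Lemma \ref{L:sum} give $2I(X,L)+1\leq0$.

(3) This is the standard argument of Li \cite{Li80}. Scale so that $\diam=1$ and let $\mu$ be the volume measure normalized to have total mass $1$. The orbifold is an $\mathrm{RCD}^*(-\Lambda,4)$ space \cite{GKMS18}. It therefore satisfies volume doubling and a Poincar\'e inequality, and hence a Sobolev inequality, with constants depending only on $\Lambda$. For $a\in\ker D_A$, Lemma \ref{L:Weitz} gives $\Delta|a|^2\geq-2\Lambda|a|^2$. Moser iteration yields
\[ \sup|a|^2\leq C'(\Lambda)\int_X|a|^2\,d\mu. \]
Let $a_1,\dots,a_N$ be an $L^2(\mu)$-orthonormal basis of $\ker D_A$. The function $\sum_j|a_j|^2$ does not depend on the basis. At a given smooth point we can choose the basis so that all but four of the $a_j$ vanish there. Hence $\sum_j|a_j|^2\leq4C'(\Lambda)$, and integration gives $N\leq4C'(\Lambda)$.
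\end{proof}

\begin{remark}\label{R:smooth}
If $X$ is a simply-connected manifold with $b^-(X)=0$, then $I(X,L)=-1-b^+(X)-c_1(L)^2$ is always negative. The singular terms in Kawasaki's formula are thus essential.
\end{remark}

\section{Construction of the building blocks}\label{S:blocks}

We split $S^5$ along $\{|z_0|^2=\frac12\}$ into $D^2\times S^3$ and $S^1\times D^4$. This gives a decomposition
\begin{equation}\label{EQ:dec}
\C P(w)=W\cup_{S^3/\Gamma}B,\qquad W=(D^2\times S^3)/S^1,\qquad B=D^4/\Gamma.
\end{equation}
Here $\Gamma=\Z/w_0$ acts on $\C^2$ with weights $(w_1,w_2)$. We construct metrics with round and convex boundary on $W$ and on connected sums of $B$.

\subsection{The metric on $W$}

\begin{proposition}\label{P:W}
The orbifold $W$ has a metric of positive Ricci curvature whose boundary is convex and carries the standard round metric of $S^3/\Gamma$.
\end{proposition}
\begin{proof}
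As in \cite{Ch73}, let $D^2$ be a round hemisphere of radius $R$, let $S^3$ be round, and give $W$ the quotient metric. It has non-negative sectional curvature and totally geodesic boundary.

The horizontal space $\mathcal H$ is a hyperplane in $TD^2\oplus TS^3$. It projects onto $TD^2$, because the $S^3$-component $\xi$ of the action field vanishes nowhere. Let $0\neq v\in\mathcal H$. If $v$ has a non-zero $S^3$-component, choose $v'\in\mathcal H\cap TS^3$ independent of this component, which is possible since $\dim(\mathcal H\cap TS^3)\geq2$. Otherwise choose $v'\in\mathcal H$ whose $D^2$-component is independent of $v$. In both cases $v\wedge v'$ has positive curvature in the product. By O'Neill's formula $W$ has positive Ricci curvature.

Along the boundary $\mathcal{H}\cap T(S^1\times S^3)$ projects isomorphically to $TS^3$, so the boundary metric has positive sectional curvature. It is given by
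\[ ds_3^2-\frac{\xi^\flat\otimes\xi^\flat}{|\xi|^2+w_0^2R^2}. \]
Letting $R\to\infty$ joins it to the round metric through metrics of positive curvature. The claim follows from Lemma \ref{L:round}.
\end{proof}

\subsection{A family of metrics on spheres}

Let $\delta\in(0,1)$. We call a smooth odd function $\rho\colon[-1,1]\to\R$ \emph{$\delta$-admissible} if $\rho'(0)=1$ and if on $(0,1]$ we have
\[ \rho>0,\qquad \rho''\leq0,\qquad y\rho'(y)\geq(1-\delta)\rho(y). \]
These functions form a convex set containing the identity. By concavity they satisfy $y\rho'(y)\leq\rho(y)\leq y$ for $y\geq0$. Differentiating shows that
\begin{equation}\label{EQ:rho}
\rho_\kappa(y)=y\,(1+y^2/\kappa^2)^{-\delta/2}
\end{equation}
is $\delta$-admissible for every $\kappa>0$. Note that $\rho_\kappa\to0$ uniformly as $\kappa\to0$.

For $n=3,4$ write the points of $S^n\subseteq\R^{n-1}\times\C$ as $(\cos(t)u,\sin(t)e^{i\vartheta})$ with $t\in[0,\frac\pi2]$ and $u\in S^{n-2}$. Then
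\[ g^n_\rho=dt^2+\cos^2(t)\,ds_{n-2}^2+\rho(\sin t)^2d\vartheta^2 \]
is a smooth metric on $S^n$, invariant under $O(n-1)\times SO(2)$. With $y=\sin t$, its sectional curvatures are convex combinations of
\[ 1,\qquad \frac{y\rho'}{\rho},\qquad \frac{y\rho'}{\rho}-(1-y^2)\frac{\rho''}{\rho}. \]
Hence $g_\rho^n$ has sectional curvature at least $1-\delta$. Further, $\mathrm{vol}(g^3_\rho)=4\pi^2\int_0^1\rho$.

The following neck is of the type used by Perelman \cite{Pe97} and Colding--Naber \cite[Lemma 2.1]{CN13}.

\begin{lemma}\label{L:neck}
Let $\rho$ be $\delta$-admissible, let $0<\lambda<\sqrt{1-\delta}$ and set $\varepsilon=(2\int_0^1\rho)^{1/3}$. Then $[0,1]\times S^3$ has a metric of positive Ricci curvature such that the following holds.
\begin{enumerate}
\item The boundary $\{1\}\times S^3$ carries the metric $g^3_\rho$ and has principal curvatures greater than $\lambda$.
\item The boundary $\{0\}\times S^3$ is round. After scaling it to radius $1$, its principal curvatures are at least $-\varepsilon$.
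\end{enumerate}
\end{lemma}
\begin{proof}
For $\tau\in[0,1]$ consider the metrics defined by the admissible functions $(1-\tau)y+\tau\rho(y)$. Their volumes are non-increasing in $\tau$. Scale each of them down to the volume of $g_\rho^3$. By Moser's theorem we can pull them back by an isotopy so that they all have the same volume form. We obtain a path $g_\tau$ with constant volume form and $\Ric_{g_\tau}\geq2(1-\delta)g_\tau$, where $g_1=g^3_\rho$ and $g_0$ is round of radius $\varepsilon$.

Fix $\sigma\in(\lambda,\sqrt{1-\delta})$ and a smooth function $\psi\colon[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For small $\eta>0$ set $\theta=\eta^{3/2}$ and consider on $[1,e^{1/\eta}]\times S^3$ the metric
\[ ds^2+h(s)^2g_{\psi(\eta\log s)},\qquad h(s)=\sigma s^{1-\theta}. \]
Since $e^{-\sqrt\eta}\leq s^{-\theta}\leq1$, both $h/s$ and $h'$ converge uniformly to $\sigma$ as $\eta\to0$.

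The shape operator of a slice is $S=\frac{h'}h\mathrm{id}+P$. Here $P$ is traceless, because the volume form of $g_\tau$ is constant. Moreover, $P$ and its derivatives along $S^3$ are $O(\eta)/s$, and $\partial_sP=O(\eta)/s^2$. For a unit vector $v$ tangent to a slice we obtain
\begin{align*}
\Ric(\partial_s,\partial_s)&=-3\frac{h''}h-|P|^2=\frac{3\theta(1-\theta)+O(\eta^2)}{s^2},\\
\Ric(\partial_s,v)&=(\mathrm{div}\,P)(v)=\frac{O(\eta)}{s^2},\\
\Ric(v,v)&\geq\frac{2(1-\delta)-2h'^2}{h^2}-\frac{h''}h+\frac{O(\eta)}{s^2}\geq\frac c{s^2},
\end{align*}
where $c>0$ is independent of $\eta$. Since $\eta^2/\theta\to0$, the Ricci tensor is positive definite for small $\eta$.

Near both ends $P=0$. After we divide all lengths by $h(e^{1/\eta})$, the outer boundary carries $g_\rho^3$ and has principal curvatures $h'(e^{1/\eta})$, which exceed $\lambda$ for small $\eta$. Before rescaling, the inner boundary has radius $\varepsilon h(1)$ and principal curvatures $-h'(1)/h(1)$. At radius $1$ these become $-\varepsilon h'(1)\geq-\varepsilon$.
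\end{proof}

\subsection{The metric on connected sums of $B$}

\begin{proposition}\label{P:B}
Let $Y_1,\dots,Y_k$ be closed orbifolds that admit core metrics. Then $B\#Y_1\#\dots\#Y_k$ has a metric of positive Ricci curvature whose boundary is convex and carries the standard round metric of $S^3/\Gamma$.
\end{proposition}
\begin{proof}
Choose core metrics on the $Y_i$ whose boundaries have radius $1$, and let $\nu>0$ be a lower bound for their principal curvatures.

Write $S^4\subseteq(\R\times\C)\times\C$ and identify $D^4$ with the half on which the first coordinate is non-negative. The group $\Gamma$ acts on $\C\times\C$ and preserves each metric $g_\rho^4$. Hence these metrics descend to $B$, with totally geodesic boundary $(S^3,g_\rho^3)/\Gamma$.

Choose points $p_1,\dots,p_k$ in the interior of $D^4$ that lie on the $2$-sphere $\{t=0\}$ and in distinct free $\Gamma$-orbits. Choose $r\in(0,\frac\pi2)$ so small that the closed round balls of radius $r$ about the points of these orbits are disjoint and lie in the interior of $D^4$. Then fix $\delta$ with $\cos r<\sqrt{1-\delta}$, and let $\rho=\rho_\kappa$ be as in \eqref{EQ:rho}.

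The metric $g_\rho^4$ differs from the round metric only in the coefficient of $d\vartheta^2$. In round polar coordinates about $p_i$ it is therefore
\[ ds^2+\sin^2(s)\big(d\phi^2+\cos^2(\phi)\,ds_1^2\big)+\rho(\sin s\sin\phi)^2d\vartheta^2. \]
The sphere $\{s=r\}$ carries the metric $\sin^2(r)\,g^3_{\tilde\rho}$, where $\tilde\rho(y)=\rho(y\sin r)/\sin r$ is again $\delta$-admissible. Its principal curvatures with respect to $\partial_s$ are $\cot r$, $\cot r$ and $\cot(r)\,y\rho'(y)/\rho(y)$ with $y=\sin r\sin\phi$. All of them are at most $\cot r$.

Remove the $k$ balls from $B$ and divide all lengths by $\sin r$. Each new boundary component then carries $g^3_{\tilde\rho}$ and has principal curvatures at least $-\cos r$. Choose $\kappa$ so small that $(2\int_0^1\tilde\rho)^{1/3}<\nu$. By Proposition \ref{P:glue} we can attach to each of these components the neck of Lemma \ref{L:neck} for $\tilde\rho$ and $\lambda=\cos r$. To the other end of the $i$-th neck we can then attach a rescaled copy of $Y_i\setminus(D^4)^\circ$.

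This gives a metric of positive Ricci curvature on $B\#Y_1\#\dots\#Y_k$. Its boundary is totally geodesic and carries a multiple of $g_\rho^3$. The $\Gamma$-invariant metrics defined by $(1-\tau)y+\tau\rho(y)$ join $g^3_\rho$ to the round metric, so Lemma \ref{L:round} completes the proof.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Connected sums of weighted projective planes}

\begin{proof}[Proof of Theorem \ref{T:core}]
If $w_0=1$, then $B$ is a smooth disc in \eqref{EQ:dec}, and Proposition \ref{P:W} provides a core metric. The order of the weights is irrelevant. If no weight equals $1$, then $I(\C P(w),\OO(1))=0$ by Lemma \ref{L:wpp}, and Theorem \ref{T:obstruction}(2) excludes a core metric.
\end{proof}

Theorem \ref{T:sum} is the case of two summands in the following result.

\begin{theorem}\label{T:many}
Let $X$ be a connected sum of weighted projective planes. Let $n_0$ be the number of summands with no weight equal to $1$, and $n_2$ the number of summands with at least two weights equal to $1$. Then $X$ is simply-connected and admits positive scalar curvature. Moreover:
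\begin{enumerate}
\item If $n_0\leq1$, then $X$ admits a metric of positive Ricci curvature.
\item If $n_0\geq n_2+2$, then $X$ admits no metric of non-negative Ricci curvature.
\end{enumerate}
\end{theorem}
\begin{proof}
The first claim follows from van Kampen's theorem and from the connected sum construction of \cite{GL80}, which takes place near smooth points.

(1) By Theorem \ref{T:core} we have $X=\C P(w)\#Y_1\#\dots\#Y_k$, where all $Y_i$ admit core metrics. By \eqref{EQ:dec}, $X$ is the union of $W$ and $B\#Y_1\#\dots\#Y_k$. We glue the metrics of Propositions \ref{P:W} and \ref{P:B} by Proposition \ref{P:glue}.

(2) Let $n_1$ be the number of summands with exactly one weight equal to $1$. Let $L$ be the connected sum of the trivial bundle on the summands counted by $n_2$ and of $\OO(1)$ on all others. By Lemmas \ref{L:sum} and \ref{L:wpp},
\begin{equation}\label{EQ:total}
I(X,L)=-n_1-2n_2+(n_0+n_1+n_2-1)=n_0-n_2-1.
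\end{equation}
This is positive by assumption. Since $b^-(X)=0$, Theorem \ref{T:obstruction}(1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:diam}]
By \eqref{EQ:total} we have $I(X,L)=\ell-1$. Now apply Theorem \ref{T:obstruction}(3).
\end{proof}

We do not know what happens for $2\leq n_0\leq n_2+1$. The obstruction also gives no information on $\C P(2,3,5)\#(-\C P(2,3,5))$, whose intersection form is indefinite.

\subsection{Circle actions on $5$-manifolds}

Let a pseudofree circle action on a closed, oriented $5$-manifold $P$ be generated by a unit Killing field. Then $P\to X=P/S^1$ is a Riemannian submersion with geodesic fibres. For a horizontal vector $v$, O'Neill's formula \cite[Section 9.C]{Be87} gives
\begin{equation}\label{EQ:ONeill}
\Ric_X(v,v)\geq\Ric_P(v,v).
\end{equation}

Now let $P=S^5$ and $L=S^5\times_{S^1}\C$. The orbifold $X$ is simply-connected and has the rational cohomology of $\C P^2$. We orient it so that $b^-(X)=0$. Each local group $\Gamma_x$ acts faithfully on $L_x$. The class $c_1(L)$ generates $H^2(X_\reg;\Z)\cong\Z$, and $c_1(L)^2=1/\alpha$, where $\alpha$ is the product of the orders of the local groups. In this situation the $SO(3)$-bundle $L\oplus\R$ has a compact moduli space of self-dual connections with exactly one reducible point, and the main theorem of Fintushel--Stern takes the following form.

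\begin{theorem}[{\cite{FS85}}]\label{T:FS}
For a pseudofree circle action on $S^5$, the expected dimension $R$ of the moduli space of self-dual connections on $L\oplus\R$ satisfies $R\leq0$.
\end{theorem}

By definition, $R$ is the real index of $d_A^*\oplus d_A^-$ on $1$-forms with values in $L\oplus\R$. The summand $\R$ contributes $b_1-b_0-b^-=-1$. Hence $R=2I(-X,L)-1$.

\begin{proof}[Proof of Theorem \ref{T:circle}]
(1) Let $m$ be the number of non-free orbits. Theorem \ref{T:FS} gives $I(-X,L)\leq0$, and Theorem \ref{T:obstruction}(1) gives $I(X,L)\leq0$. Since $e(X)=3$, Lemma \ref{L:Euler} yields
\[ m-3=I(X,L)+I(-X,L)\leq0. \]
The second statement follows from \eqref{EQ:ONeill}.

(2) Let $P$ be the unit circle bundle of $\OO(1)\#\OO(1)$ over $X=\C P(2,3,5)\#\C P(2,3,5)$. It is obtained from two copies of $S^5$ with the linear action of weights $(2,3,5)$ by removing a neighbourhood of a free orbit from each and gluing equivariantly. In particular, $P$ is a manifold, and it is simply-connected by van Kampen's theorem. Since $X$ admits positive scalar curvature, so does a connection metric on $P$ with sufficiently short fibres. After rescaling, the generator is a unit Killing field for this metric. If it were a unit Killing field for a metric of non-negative Ricci curvature, then $X$ would have non-negative Ricci curvature by \eqref{EQ:ONeill}, contradicting Theorem \ref{T:sum}.
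\end{proof}

\end{document}
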